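# Web bases for SL₄ skein modules of all oriented surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SL₄ skein module of every compact oriented surface, closed or not, is free over ℤ[δ], and we give an explicit basis of webs. Except on the closed torus the basis involves no choices, so the mapping class group permutes it. The basis is compatible with all cut-path filtrations at once, and it descends to clasped skein modules.

## 1. Introduction

### Previous results

Simple multicurves form a basis of the SL₂ skein module of a surface [Pz]. Kuperberg [Ku] found web bases for rank two in the disk, and Sikora and Westbury [SW] extended them to all orientable surfaces. The general questions posed in [SW] are whether such a module of graphs is free, and whether it has a basis defined by a natural property. The lack of such bases in higher rank is a known obstacle in SLₙ skein theory [LS].

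For SL₄ the disk is well understood.

- Kim [Ki] found the relations, and Cautis, Kamnitzer and Morrison [CKM] proved them complete.
- Hagemeyer [H] proved a PBW theorem for them.
- Gaetz, Pechenik, Pfannerer, Striker and Swanson [GPPSS] constructed a rotation-invariant web basis.
- Enugandla and Gaetz [EG] showed that this basis descends to clasped webs.

For general n there is a web basis for the annulus without marked points [CD], and there are rotation-invariant theta bases for polygons [CHW]. To my knowledge, no mapping class group invariant web basis was known for a simple group of rank at least three on any surface of negative Euler characteristic.

The method of [SW] does not apply to SL₄, because two of the relations do not simplify a web. Long sequences of them can wrap around the surface.

### New results

Let Σ be a compact connected oriented surface with any set of labelled boundary points. Let $S(\Sigma)$ be its SL₄ skein module over ℤ[δ], presented by Kim's relations. *Reduced* and *top* webs are defined by explicit conditions in §2. There are three kinds of *flips*: square flips, benzene flips, and the annular flips of §3.

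**Theorem A.**

1. *Flips take reduced webs to reduced webs. Any set containing exactly one web from each flip class of reduced webs is a basis of $S(\Sigma)$.*
2. *If Σ is not the closed torus, every class contains a top web, and all top webs in a class are equal in $S(\Sigma)$. They therefore give a basis $\mathcal B$ that is permuted by the mapping class group.*

On the torus, (2) holds except for certain classes of hexagonal tilings. There we complete $\mathcal B$ with arbitrary representatives of those classes. By base change, the theorem holds over every commutative ring and for every value of δ.

For a homotopy class γ of paths or closed curves, §7 defines three minimal cut weights $d_i(W,\gamma)$.

**Theorem B.** *The span of the webs satisfying any given family of inequalities $d_i(W,\gamma)\le c_{i,\gamma}$ is spanned by a subset of $\mathcal B$. For any system of clasps on ∂Σ, the nonzero images of $\mathcal B$ form a basis of the quotient of $S(\Sigma)$ by the partially convex webs.*

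### Method

Lemmas 2 and 9 adapt arguments used for the swap map of [EG, §7]. There one studies a ladder between two strands. A wrongly oriented rung can be moved along the ladder by square flips, a crossing can be moved along an oriented ladder by benzene flips, and the two kinds of flip commute away from each other.

We use similar local facts to shorten any sequence of flips that connects two ways of simplifying a web. The only sequences that cannot be shortened run once around an embedded closed ladder. They produce an infinite family of annular relations, and nothing else. Theorem B then follows from the cut-path method of [Ku] and [EG, §3].

## 2. Webs

### 2.1 The skein module

Put $[3]=\delta^2-1$ and $[4]=\delta^3-2\delta$. Fix finitely many points of ∂Σ, each labelled *in*, *out* or *thick*.

A *web* is an embedded graph ending at these points, with oriented *thin* edges and unoriented *thick* edges. *Loops* (circles without vertices) are allowed. Each interior vertex meets one thick edge and two thin edges. The thin edges are both incoming (a *sink*) or both outgoing (a *source*). The *size* of a web is its number of interior vertices.

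We make two conventions.

- A thick edge between two sinks or two sources is contracted to a 4-valent vertex, which counts twice in the size. Webs with isotopic contractions are identified. This is the relation I = H. Edges and faces refer to the contracted graph, in which adjacent interior vertices have opposite types.
- A loop bounding a disk that contains no vertices is erased, with a factor $[4]$ if it is thin and $(\delta^2-2)[3]$ if it is thick.

A *polygon* is a face that is an open disk disjoint from ∂Σ. A *benzene* is a hexagon whose sides are alternately thin and thick. Digons, squares and benzenes are *small*. Faces are *adjacent* if they share an edge.

We often use the following **parity rule**. Going counterclockwise around a polygon, the sides run alternately from source to sink and from sink to source. The faces on the two sides of an edge traverse it in opposite directions.

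It follows that no small face lies on both sides of an edge. The two occurrences would be an odd distance apart. They would then be consecutive, which needs a univalent vertex, or opposite in a benzene, where the thicknesses differ. So after expanding its 4-valent corners, with the new thick edges pointing outward, a small face is an embedded polygon with one *leg* at each corner.

The module $S(\Sigma)$ is spanned by webs, subject to one relation at each small face.

- **(R1)** A digon with two thin sides is δ times a thick edge. A digon with one thick side is $[3]$ times a thin edge.
- **(R2)** A square with one thick side is the sum of two webs. In the first, the two thin legs are joined and the two thick legs are joined. In the second, each thin leg meets the neighbouring thick leg at a vertex, and a thin edge joins these two vertices.
- **(R3)** A square with two thick sides is δ times the pair of thin arcs running along its thick sides, plus the pair running along its thin sides.
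- **(R4)** A *thin square*, with four thin sides, is unchanged when these sides are reversed.
- **(R5)** Let $H$ be a benzene and let $H'$ be obtained by exchanging its thin and thick sides. Let $A(H)$ be the three thin arcs running along the thick sides of $H$. Then $H-A(H)=H'-A(H')$.

Up to sign conventions these are Kim's relations, with $\delta=\pm(q+q^{-1})$. They hold for $U_q(\mathfrak{sl}_4)$-invariants and present them for generic $q$ [Ki, CKM]. They are invariant under reflection and under reversal of all arrows.

A face $F$ as in (R1)–(R3) is *bad*. We write $r(W,F)$ for the right side of its relation, which consists of smaller webs.

The changes in (R4) and (R5) are the *square flip* and the *benzene flip*, written $W\mapsto W^F$. They preserve size, and their relations read
$$W=W^F+\kappa(W,F).$$
Here $\kappa=0$ for a square and $\kappa=A(H)-A(H')$ for a benzene. We identify the faces of $W$ and $W^F$.

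A benzene is *top* if its thick sides run clockwise from sink to source. A web is *top* if all its benzenes are top.

### 2.2 Reduced webs

Contracting all thick edges between interior vertices gives the *shadow* of a web. At a 4-valent vertex of the shadow, the edges are all incoming, all outgoing, or in, in, out, out in cyclic order. In the last case the vertex is *transmitting*. A *strand* goes straight through each 4-valent vertex.

A corner is *coherent* if one of its edges enters and the other leaves. The coherent corners of a polygon correspond to its thick sides. Hence:

- a polygon with at most two thin sides is bad;
- a polygon with three thin sides is a benzene if they are cyclically oriented, and is otherwise a square with one thick side;
- no other polygon is bad.

A square flip preserves the unoriented shadow. A benzene flip preserves the contracted graph apart from the thickness of edges. On the shadow it is a triangle (third Reidemeister) move. This gives part (a) of the next lemma.

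**Lemma 1.** *(a) After a square flip, a bad face is bad or a benzene. After a benzene flip, it is bad or a thin square.*

*(b) If a benzene $F$ is adjacent to a thin square $G$, then $F$ is bad in $W^G$ and $G$ is bad in $W^F$.*

*Proof of (b).* The square contains one or two of the three disjoint thin sides of $F$. Flipping $G$ reverses exactly these sides of $F$. Flipping $F$ makes them thick. ∎

Let $e_0$ be a thin side of a benzene. Leave the benzene through $e_0$. As long as the face entered is a polygon with four thin sides, leave it through the opposite thin side. The edges $e_0,e_1,\dots$ crossed in this way are the *rungs* of a *ladder*. The ladder is *oriented* if all rungs cross our path in the same direction.

**Definition.** A web is *reduced* if it has no bad face and every ladder leaving a benzene is oriented.

**Lemma 2.** *A web is reduced if and only if no sequence of square flips, possibly empty, produces a bad face.*

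*Proof.* Opposite sides of a thin square point in opposite directions, so no thin square lies on an oriented ladder. A square flip in a reduced web therefore reverses no rung, and the result is again reduced.

For the converse we follow [EG, §7.1]. Suppose that a ladder leaving a benzene $F$ first fails to be oriented at $e_j$. The corners of $F$ at $e_0$ are coherent, so both ends of $e_0$ are transmitting. Inductively, both ends of $e_1,\dots,e_{j-1}$ are transmitting, and the face between $e_{j-1}$ and $e_j$ is a thin square. Flip it. If it is adjacent to $F$, then $F$ becomes bad. Otherwise the ladder now fails at an earlier rung, and we repeat. ∎

### 2.3 The disk

We use the following result, stated for thin boundary points. Call a web in a disk *well-oriented* if it satisfies three conditions:

- it has no loops or closed strands;
- no strand crosses itself, and no two strands cross twice;
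- every triangle formed by three strands has cyclically oriented boundary.

**Theorem** ([GPPSS, Theorems A and B, Proposition 3.21, Theorem 3.25]). *One can choose a representative of each class of well-oriented webs under square and benzene flips so that their $U_q(\mathfrak{sl}_4)$-invariants are linearly independent over ℂ(q).*

The next lemma is an integral form of Hagemeyer's PBW theorem [H].

**Lemma 3.** *For a disk $D$, the module $S(D)$ is free. A combination of webs of size less than $n$ that vanishes in $S(D)$ is a combination of relations among webs of size less than $n$.*

*Proof.* Call a web *stable* if square and benzene flips never produce a bad face. By induction on size, every web can be rewritten, without increasing size, in terms of chosen representatives of the stable classes. So it suffices to choose representatives that are linearly independent.

Attaching a trivalent vertex at each thick boundary point changes no polygon and identifies no classes. We may therefore assume that all boundary points are thin. It remains to show that a stable web is well-oriented.

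All triangular faces of its shadow are benzenes, so every sequence of triangle moves is realized by flips. We use two classical facts about curves in a disk, going back to Steinitz and Ringel (see [CIM]).

- If there is a closed curve, a self-crossing or a double crossing, then triangle moves produce an empty circle, monogon or bigon.
- Otherwise, any two systems with the same pairing of endpoints are related by triangle moves.

The first fact excludes closed strands, self-crossings and double crossings. Applied inside an innermost loop, it also excludes loops.

By the second fact, any three pairwise crossing strands can be made to bound a face, which must be a benzene. Benzene flips do not change the directions of the edges at the crossing of two given strands. So every corner of a triangle of strands is coherent. Every other vertex on its boundary is a corner of another such triangle, and hence is transmitting. The boundary is therefore cyclically oriented. ∎

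## 3. Annular flips

We describe webs in a horizontal strip with two *rails*, using shadows. A vertical section has type $+$ if the top rail points right and the bottom rail points left. It has type $-$ if both are reversed. Words in the following tiles are read from left to right.

- $a\colon +\to+$ and $b\colon -\to-$. A vertical strand, pointing up, crosses both rails.
- $s\colon -\to+$. The same picture, but the edge between the rails points down, while the two outer legs still point up. The top vertex is a source and the bottom vertex is a sink.
- $x\colon +\to-$ and $y\colon -\to+$. The two rails cross at a transmitting vertex.
- $c$ is an arc ⊂ joining the two rails on its right, and $\bar c$ is an arc ⊃.
- $t\colon \emptyset\to+$ is a vertical thick edge. Its top end is a source meeting an upper leg and the top rail. Its bottom end is a sink meeting a lower leg and the bottom rail. Its left–right mirror image is $\bar t\colon -\to\emptyset$.

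Relations (R1)–(R4) give
$$
\begin{gathered}
cs=\delta t,\qquad s\bar c=\delta\bar t,\qquad xs=a+\bar c\,t,\qquad sx=b+\bar t\,c,\\
xy=1_++\delta\,\bar c c,\qquad yx=1_-+\delta\,\bar c c,\qquad sa=bs .
\end{gathered}\tag{1}
$$
For $k\ge1$ we get $c\,s\,a^{k-1}\bar c=c\,b^{k-1}s\,\bar c$. By Lemma 3 we may cancel δ, so in the skein module of a disk
$$t\,a^{k-1}\bar c=c\,b^{k-1}\bar t. \tag{2}$$

Write tr for closing the strip into an annulus. The webs $\operatorname{tr}(xsa^{k-1})$ and $\operatorname{tr}(b^{k-1}sx)$ are related by square flips. Applying (R2) to $xs$ and to $sx$ gives, respectively,
$$\operatorname{tr}(a^k)+t\,a^{k-1}\bar c\qquad\text{and}\qquad \operatorname{tr}(b^k)+c\,b^{k-1}\bar t. \tag{3}$$

**Definition.** An *annular flip* is either of the following changes inside an embedded annulus.

- A *ladder flip* exchanges $\operatorname{tr}(a^k)$ and $\operatorname{tr}(b^k)$, for some $k\ge1$.
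- A *loop swap* exchanges two loops that bound an annular face.

We put $\kappa=0$ for annular flips.

**Lemma 4.** *Webs related by an annular flip are equal in $S(\Sigma)$.*

*Proof.* For ladder flips, combine (2) and (3). For oppositely oriented thin loops, compare the reductions of $\operatorname{tr}(xy)$ at its two squares.

For a thin loop and a thick loop, glue two squares $F,G$ into an annulus along two thin edges. Make the outer side of $F$ and the inner side of $G$ thick. Relation (R2) at $F$ gives a thin loop outside a thick loop, plus a theta graph. By (R1) the theta graph is $[3]$ times a thin loop. Relation (R2) at $G$ gives the two loops in the other order, again plus $[3]$ times a thin loop. Corresponding thin loops have the same orientation, because the relations preserve the flow around the annulus modulo 4, where thin edges count ±1 and thick edges count 2. ∎

## 4. Two overlapping relations

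Fix $n$. Let $M_n$ be the span of the webs of size less than $n$, modulo the relations (R1)–(R5) and the annular flips among such webs. Write ≡ for equality in $M_n$. In §§4–6, $W$ has size $n$. We use two principles.

**Disk principle.** Suppose two combinations of webs of size less than $n$ agree outside a disk and are equal in the skein module of that disk. Then they are congruent, by Lemma 3.

**Disjointness principle.** Small faces that are not adjacent can meet only at opposite corners of 4-valent vertices. After expanding these vertices, the faces lie in disjoint disks. Each relation can then be applied to every term of the other, and the two orders give the same result. The same holds for a small face disjoint from the annulus of an annular flip.

**Lemma 5.** *Let $F\ne G$ be small faces of $W$.*

*(a) If both are bad, then $r(W,F)\equiv r(W,G)$.*

*(b) If $G$ can be flipped and $F$ is bad in both $W$ and $W^G$, then $r(W,F)\equiv r(W^G,F)+\kappa(W,G)$.*

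*(c) If $F$ is a benzene and $G$ is an adjacent thin square, then $r(W^G,F)\equiv r(W^F,G)+\kappa(W,F)$.*

*Proof.* If the faces share no edge, use the disjointness principle. If they share exactly one edge, all other contacts are at opposite corners of 4-valent vertices. After expansion their union is an embedded disk, and the disk principle applies. So suppose they share at least two edges.

Two shared edges cannot be consecutive on either face. Suppose they meet at a corner of one face, at a vertex $v$. The other face occupies both neighbouring corners. It does not lie on both sides of an edge, so $v$ is 4-valent. That face has two corners at $v$, so it is a thin square. By the parity rule the two edges are consecutive on it too, so the first face is also a thin square. This is excluded in (a)–(c).

Hence exactly two edges are shared. They are opposite on a square, and at distance two on a benzene. The union of the two faces is an embedded annulus.

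*Two squares, with $F$ bad.* There are five cases. In the last three, both shared edges are thin.

1. Both shared edges are thick. The web is $\operatorname{tr}(xy)$, and the two reductions differ by a loop swap.
2. One shared edge is thick. The web is $\operatorname{tr}(xs)$. Use (2) and (3) with $k=1$.
3. Each square has one thick side. By the computation in Lemma 4, the two reductions differ by (R1) and a loop swap.
4. $F$ has two thick sides, so $G$ is thin. Then $r(W,F)$ is $[4]$ plus δ times two oppositely oriented loops. Flipping $G$ reverses both loops, which is a loop swap.
5. $F$ has one thick side and $G$ is thin. Then $F$ is a benzene in $W^G$, so there is nothing to prove.

*A square and a benzene.* The shared edges have equal thickness, and the other two sides of the square are legs of the benzene. So the square is thin either before or after the benzene flip, and only (c) needs proof.

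Label the benzene $F$ as $v_1\dots v_6$, with sources $v_1,v_3,v_5$ and thick sides $v_1v_2$, $v_3v_4$, $v_5v_6$. We may assume that $G$ shares $v_2v_3$ and $v_4v_5$. Its other sides are $f\colon v_3\to v_4$ and $g\colon v_5\to v_2$. Only the legs at $v_1$ and $v_6$ leave the annulus. Define:

- $P$, the arc joining these legs along $v_6v_1$;
- $Q$, the arc joining them the other way round, along $g$;
- $Z$, the web in which $v_1$ and $v_6$ are joined by a thick edge along $P$ and a thin edge along $Q$;
- $o$, the essential thin loop on the side without legs, oriented like $f$, and $\bar o$, its reverse.

Directly from the definition,
$$\kappa(W,F)=Qo-[4]P.$$
Applying (R3) at $G$ and then (R1) gives
$$r(W^F,G)\equiv\delta[3]P+Z\bar o.$$
In $W^G$, the first term of (R2) at $F$ is $Z\bar o$. In the second term, $G$ is a square with two thick sides. Applying (R3) there gives
$$r(W^G,F)\equiv Z\bar o+\delta P+Qo.$$
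Since $\delta[3]-[4]=\delta$, this proves (c). ∎

Every face with a corner on a closed ladder $\operatorname{tr}(a^k)$ or $\operatorname{tr}(b^k)$ has a thick side and two consecutive thin sides. Therefore

(∗) *thin squares and benzenes are disjoint from the annulus of any annular flip.*

**Lemma 6.** *Let $W'$ be obtained from $W$ by an annular flip, and let $F$ be bad in $W$. Then $F$ is bad in $W'$, and $r(W,F)\equiv r(W',F)$.*

*Proof.* By disjointness we may assume that the flip is a ladder flip and that $F$ touches the ladder. The faces between the rails are hexagons, so $F$ lies outside the rails. Its sides are a leg, a rail edge, a thick edge and the next leg. Thus $k\ge2$, and two consecutive legs meet at a vertex.

By symmetry these are the upper legs of the first two tiles. Write μ for the operation of joining them at a vertex. Locally $W=\operatorname{tr}\mu(a^k)$ and $W'=\operatorname{tr}\mu(b^k)$, and $F$ is bad in both.

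Let $Y=\mu(sa^{k-1})$, which equals $\mu(b^{k-1}s)$ in the skein module of the strip. In $Y$, the face below the joining vertex is a square with one thick side. Apply (R2) there. The first term loses four vertices. The second loses two, and in it the face between the first two tiles is a bad square, which loses at least two more. So $Y$ equals a combination $Y_0$ of webs with at least four fewer vertices.

By (1), in the skein module of the strip,
$$r(\mu(a^k),F)=xY_0-\mu(\bar c\,t\,a^{k-1}),\qquad r(\mu(b^k),F)=Y_0x-\mu(b^{k-1}\bar t\,c).$$
The tile $x$ has size 2, so every web here is smaller than $\mu(a^k)$. By the disk principle both equations become congruences in Σ. Finally $\operatorname{tr}(xY_0)=\operatorname{tr}(Y_0x)$, and the closures of the last terms are congruent by (2). ∎

## 5. Webs that are not reduced

A *chain* of length $m$ is a sequence of square flips
$$W_0,\quad W_1=W_0^{S_1},\quad\dots,\quad W_m=W_{m-1}^{S_m},$$
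together with a bad face $F$ of $W_0$ and a bad face $F'$ of $W_m$. Its *defect* is $r(W_0,F)-r(W_m,F')\in M_n$.

**Proposition 7.** *Every chain has defect zero.*

*Proof.* Suppose not. Call a chain *minimal* if it has the least length among chains with nonzero defect, and take such a chain.

By Lemma 5(a), $m\ge1$. No $W_j$ with $0<j<m$ has a bad face, since otherwise the chain splits into two shorter ones. The face $F$ is not bad in $W_1$, since otherwise Lemma 5(b) shortens the chain. So $F$ has three thin sides and is adjacent to $S_1$. It is a benzene in $W_1$ and in every intermediate web.

**Step 1. None of $S_2,\dots,S_m$ is adjacent to $F$.**

For $2\le j<m$ this follows from Lemma 1(b). Put $X_j=W_j^F$ whenever $F$ is a benzene in $W_j$, and put $\kappa=\kappa(W_1,F)$. If $S_j$ is not adjacent to $F$, disjointness gives $X_j=X_{j-1}^{S_j}$ and $\kappa(W_j,F)\equiv\kappa(W_{j-1},F)$. Lemma 5(c) at $W_1$ gives
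$$r(W_0,F)\equiv r(X_1,S_1)+\kappa. \tag{4}$$

Suppose that $m\ge2$ and $S_m$ is adjacent to $F$. Then $F$ is bad in $W_m$, and Lemma 5(a),(c) give
$$r(W_m,F')\equiv r(W_m,F)\equiv r(X_{m-1},S_m)+\kappa .$$
So $X_1,\dots,X_{m-1}$ is a shorter chain with the same defect, a contradiction.

Hence $F$ is a benzene in $W_m$. In particular $F\ne F'$, and $X_1,\dots,X_m$ are all defined.

**Step 2. The chain can be rotated.**

If $F'$ were bad in $X_m$, then (4) and Lemma 5(b) would make $X_1,\dots,X_m$ a shorter chain with the same defect. So $F'$ is a thin square in $X_m$.

The reversed chain is also minimal, so $F'$ has three thin sides in $W_m$. It follows that in $W_m$ the faces $F$ and $F'$ share exactly one edge, the thick side of $F'$.

Put $X_{m+1}=X_m^{F'}$. Lemma 5(c) at $X_m$ gives
$$r(X_{m+1},F)\equiv r(W_m,F')-\kappa .$$
With (4), this shows that $X_1,\dots,X_{m+1}$, with bad faces $S_1$ and $F$, is a chain of length $m$ with the same defect. Write
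$$(G_0,\dots,G_{m+1})=(F,S_1,\dots,S_m,F').$$
We have shown that every minimal chain can be *rotated* to a minimal chain with faces $(G_1,\dots,G_{m+1},G_0)$.

**Step 3. The faces form an embedded closed ladder.**

In every minimal chain $G_0$ differs from the other $G_j$. By rotation, all the $G_j$ are distinct. Steps 1 and 2 for the reversed chain show that, in $W_0$, the face $F'$ is a benzene whose only common edge with $F$ is the thick side of $F$. Let $p$ be the corresponding vertex of the shadow.

We prove the following for $0\le i\le m$, by induction on $i$ and for all minimal chains at once.

> $G_i$ shares a thin side $e_{i+1}$ with $G_{i+1}$. This side is opposite $p$ if $i=0$, and opposite a thin side shared with $G_{i-1}$ if $i>0$. No $G_j$ lies beyond either of the other two thin sides of $G_i$.

Let $i=0$. Flipping $S_1$ makes $F$ a benzene. So $S_1$ contains either just the side of $F$ opposite $p$, or just its two other thin sides. The second possibility is case 5 of Lemma 5. There the face beyond the thick side of $F$ has a boundary circle with a single thin edge, so it cannot be the benzene $F'$. Thus the first possibility holds. The two other thin sides do not lead to $F$, $S_1$ or $F'$, and by Step 1 they do not lead to $S_2,\dots,S_m$.

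For $i>0$, apply the statement for $i-1$ to the rotated chain. The flip $W_1\mapsto X_1$ turns $e_1$ into the thick side of $S_1$, and changes no other side of $S_1,\dots,S_m$. This gives the statement for $i$.

The case $i=0$ for the reversed chain describes $F'$ in the same way. So in the shadow the $G_j$ form a band that starts and ends at $p$, with rungs $e_1,\dots,e_{m+1}$. No $G_j$ lies beyond a rail, so at $p$ and at each end of a rung exactly two corners belong to the band. The band therefore has an embedded annular neighbourhood.

**Step 4. The defect vanishes.**

Each $S_j$ is flipped once, and at that moment $e_j$ and $e_{j+1}$ point in opposite directions. So, up to reflection, $e_1$ points down and $e_2,\dots,e_{m+1}$ point up in $W_0$.

The rails of $S_j$ do not change before its flip, so they have type $+$ in $W_0$. The rails of the benzene $F'$ also have type $+$, and those of $F$ have type $-$. This determines every vertex. In the annulus,
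$$W_0=\operatorname{tr}(xsa^m),\qquad W_m=\operatorname{tr}(b^msx).$$
The two reductions are given by (3) with $k=m+1$. They are congruent by (2), the disk principle, and a ladder flip of size $n-2$. This is a contradiction. ∎

If $W$ is not reduced, Lemma 2 gives square flips leading to a web $\tilde W$ with a bad face $F$. By Proposition 7, the element
$$r(W):=r(\tilde W,F)\in M_n$$
does not depend on these choices.

**Proposition 8.** *Suppose that $W$ is not reduced and that $W\mapsto W'$ is any flip, with correction term κ. Then $W'$ is not reduced, and $r(W)\equiv r(W')+\kappa$.*

*Proof.* This is clear for square flips. For the other flips, use induction on the number $m$ of square flips needed to reach a bad face from $W$.

Let $m>0$, and let $S$ be the first square. If $S$ is disjoint from the given flip, commute the two flips and use induction. Otherwise, by (∗), the given flip is at a benzene adjacent to $S$. Then Lemmas 1(b) and 5(c) give the claim.

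Let $m=0$, with bad face $F$. For an annular flip use Lemma 6. For a benzene flip use Lemma 5(b) if $F$ remains bad. Otherwise $F$ is a thin square of $W'$ adjacent to the benzene, and we apply Lemmas 1(b) and 5(c) to $W'$. ∎

Flips are reversible, so they also take reduced webs to reduced webs.

## 6. Reduced webs and the proof of Theorem A

Call a benzene flip *upward* if it makes that benzene top. Call a class of reduced webs *exceptional* if it contains an infinite sequence of upward flips.

**Lemma 9.** *Exceptional classes occur only on the closed torus. Their webs are trivalent hexagonal tilings and admit only benzene flips.*

*Proof.* The argument is that of [EG, §7.3] and [Pr]. Benzene flips fix the underlying graph. Between two upward flips at a face, each of its sides must change back, so each neighbouring face must be flipped. Hence, if one face is flipped infinitely often, all faces are. Then Σ is closed and is tiled by hexagons meeting three at a vertex, so χ(Σ) = 0.

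There are no squares or loops. By (∗), a closed ladder would survive every sequence of benzene flips, and its faces could never be flipped. So there are no ladder flips either. ∎

**Proposition 10.** *Assume that $M_n$ is free. Along any closed sequence of flips of reduced webs of size $n$, the correction terms sum to zero in $M_n$. A class that is not exceptional contains a top web, unique up to square and annular flips.*

*Proof.* For the first claim it suffices to find a function $h$ on each class with $\kappa\equiv h(W)-h(W')$ for every flip $W\mapsto W'$.

*Classes that are not exceptional.* Adjacent benzenes share a thick edge, because each vertex has only one thick edge. So exactly one of them is top. Two different upward flips are therefore disjoint, and they commute.

Upward flips terminate. By the usual diamond argument, all maximal upward sequences from $W$ end at the same top web $T(W)$, and their correction terms have the same sum $h(W)\in M_n$. The required identity then holds for benzene flips.

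In a reduced web, square and annular flips are disjoint from all benzenes, by Lemma 1(b), Lemma 2 and (∗). So they neither create nor destroy benzenes, and they commute with upward flips. They preserve $h$, and they change $T(W)$ by a square or annular flip. This proves both claims for these classes.

*Exceptional classes.* Choose a field $K\supset\mathbb Q(\delta)$ containing a root $z$ of
$$1+3\delta z+3[3]z^2+[4]z^3=0 .$$
Since $M_n$ is free, it embeds in $K\otimes M_n$, and we may work there.

Form $W^*$ by replacing each thick edge of $W$ by itself plus $z$ times two parallel thin arcs. Expand this at a benzene $H$. Replacing one, two or three thick sides leaves a square, a digon or a loop, respectively. Relations among smaller webs therefore turn $H^*$ into
$$H+zC+\bigl(3\delta z+3[3]z^2+[4]z^3\bigr)A(H)=H-A(H)+zC .$$
Here $C$ is the sum of the three noncrossing matchings of the six legs that contain a diameter. The same $C$ appears for $H'$.

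Now compare $W^*$ with $(W')^*$, where $W'$ is the flip of $W$ at $H$. The terms in which some thick edge outside $H$ has been replaced cancel, by (R5) in size less than $n$. The remaining terms give $W-W'-\kappa$. So $h(W)=W-W^*$, which is a combination of smaller webs, has the required property. ∎

**Proof of Theorem A.** Choose one web in each class of reduced webs. We show by induction that $M_n$ is free on the chosen webs of size less than $n$. This is trivial for $n=0$.

Let $E$ be the free module on the chosen webs of size $n$. Define a map $N\colon M_{n+1}\to M_n\oplus E$ on webs as follows.

- A web of size less than $n$ goes to its class in $M_n$.
- A web $W$ of size $n$ that is not reduced goes to $r(W)$.
- A reduced web of size $n$ goes to its chosen representative, plus the sum of the correction terms along a sequence of flips leading there. This is well defined by Proposition 10.

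The map respects (R1)–(R3) in size $n$ by Proposition 7. It respects all flip relations in size $n$ by Propositions 8 and 10. So $N$ is well defined. By construction it is inverse to the natural map $M_n\oplus E\to M_{n+1}$, which completes the induction.

By Lemma 4, $S(\Sigma)$ is the direct limit of the $M_n$. This proves (1). Part (2) follows from Lemma 9 and Proposition 10, since square and annular flips are equalities in $S(\Sigma)$. ∎

The ladder flips cannot be omitted. For example, $\operatorname{tr}(a)$ and $\operatorname{tr}(b)$ are non-isotopic webs in an annulus with no small face, yet they are equal in the skein module.

## 7. Cut paths and clasps

Draw a web with trivalent vertices, and consider an oriented path transverse to it. Its *weight* is a sum of fundamental weights. A thick edge contributes $\omega_2$, and a thin edge contributes $\omega_1$ or $\omega_3$ according to the direction of crossing. Define three *lengths* by their values on $(\omega_1,\omega_2,\omega_3)$:
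$$\ell_1=(3,2,1),\qquad \ell_2=(1,2,1),\qquad \ell_3=(1,2,3).$$

These are positive multiples of the coordinates in the basis of simple roots. So the weights of homotopic paths satisfy $\nu\ge\lambda$ in dominance order exactly when $\ell_i(\nu)\ge\ell_i(\lambda)$ for all $i$. Homotopic paths have the same $\ell_1$ and $\ell_3$ modulo 4, and the same $\ell_2$ modulo 2.

Let γ be a homotopy class of paths with fixed unmarked endpoints on ∂Σ, or a free homotopy class of closed curves. Let $d_i(W,\gamma)$ be the least $\ell_i$-length of a representative.

**Lemma 11.** *The numbers $d_i(W,\gamma)$ are unchanged by I = H. They do not increase when $W$ is replaced by any other term of a relation (R1)–(R5) at one of its faces.*

*Proof.* It suffices to compare distances between boundary regions inside the disk of the relation. Routes along its boundary circle are available in every term, so we ask when such a route is shortest in $W$.

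For neighbouring regions, the congruences show that crossing the leg between them is shortest. Other pairs of regions are at distance at least 2. For them, a boundary route is shortest for $\ell_2$ if its length is at most 3, and shortest for $\ell_1$ or $\ell_3$ if its length is at most 5. Reading off the legs, such a route exists in all but two cases.

- Opposite regions of a thin square, for $\ell_2$. This length ignores orientations, so the flip does not change it.
- Opposite regions of a benzene, for $\ell_1$ or $\ell_3$, when the boundary route has length 7. All four terms of (R5) then contain a route of length 3, which is shortest. In $H$ and $H'$ it crosses one thick side and one thin side. In $A(H)$ and $A(H')$ it crosses one arc. ∎

A *clasp* is an interval of ∂Σ with unmarked endpoints. Viewed as a path, it has a weight λ. Extending [Ku, EG], call a web *partially convex* if some path homotopic to a clasp, relative to its endpoints, has weight $\not\ge\lambda$. We define the clasped skein module to be the quotient of $S(\Sigma)$ by these webs. For a disk and generic $q$, it is the space of invariants of $\bigotimes_j V_q(\lambda_j)$, by [EG].

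**Proof of Theorem B.** Every web can be expanded in $\mathcal B$ using only (R1)–(R5), by induction on size. If it is not reduced, use square flips and simplify a bad face. If it is reduced, use benzene flips to reach a top web, or the chosen representative of an exceptional class.

By Lemma 11, no $d_i(\,\cdot\,,\gamma)$ increases in this process. So the span of the webs satisfying the given inequalities is spanned by the elements of $\mathcal B$ that are represented by such webs.

A web is partially convex exactly when $d_i(W,\gamma)\le\ell_i(\lambda)-1$ for some $i$ and some clasp γ of weight λ. The span of these webs is a sum of submodules of the kind just considered. It is therefore spanned by the elements of $\mathcal B$ that are represented by partially convex webs. The remaining elements of $\mathcal B$ give a basis of the quotient. ∎
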